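\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\Pr}{\mathbf P}
\newcommand{\Ex}{\mathbf E}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\mathsf h}
\newcommand{\dd}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Res}{Res}

\title[Speed-$N^2$ LDP of the colored TASEP]{Speed-$N^2$ Large Deviations of the Colored\\ Totally Asymmetric Exclusion Process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60F10; Secondary 82C22, 82B23}
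\keywords{Large deviations, multi-species exclusion process, directed metric, Gelfand--Tsetlin patterns.}

\begin{document}

\begin{abstract}
Run the Totally Asymmetric Simple Exclusion Process (TASEP) from all initial conditions and all starting times, with one set of Poisson clocks. The result is the colored TASEP, or equivalently a random directed metric on spacetime. We prove a full Large Deviation Principle (LDP) for this metric at speed $N^2$, and we compute the rate function. It is the integral of a convex functional of the local flux function, given by a dilogarithmic variational problem on a triangle. The main ingredient is an exact formula for the joint current cumulant generating function of the TASEP on a ring with any number of species.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the large deviations of the TASEP when all initial conditions are observed at once. Let $\omega$ be a Poisson process of unit intensity on $\R\times\Z$, whose points we call \textbf{marks}. A height profile is a function $\h:\Z\to\Z$ with increments in $\{0,1\}$. A mark at $(t,x)$ performs, at time $t$, the update
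\begin{equation}\label{eq:update}
\h(x)\longmapsto\min\{\h(x-1)+1,\ \h(x+1)\}.
\end{equation}
The unit increments are particles that jump to the left. Driving all profiles by the same marks gives the basic coupling. Let $\dd(s,x;t,y)$ be the height at $(t,y)$ of the process started at time $s$ from the wedge $(\,\cdot-x)_+$. Every height process satisfies \cite{Sep}
\begin{equation}\label{eq:envelope}
\h(t,y)=\min_{x\in\Z}\{\h(s,x)+\dd(s,x;t,y)\}.
\end{equation}
We call $\dd$ the \textbf{TASEP metric}. It is also the height function of the colored TASEP. Indeed, give each site of $\frac12+\Z$ its own color at time $s$, and let a mark exchange the two adjacent colors if they are still in their original order. Then $\dd(s,x;t,y)$ counts the colors that start to the right of $x$ and lie to the left of $y$ at time $t$.

Under hyperbolic scaling, heights converge to solutions of $h_t=\chi(h_\xi)$, with flux function $\chi(\rho):=\rho(1-\rho)$ \cite{Rost,Sep}. Deviations below this limit have speed $N$. They were studied by Jensen and Varadhan \cite{Jen,Var}, and the LDP is due to Quastel and Tsai \cite{QT}. Deviations above the limit have speed $N^2$. For a single height function, Olla and Tsai \cite{OT} proved upper and lower bounds at this speed. Their bounds do not match, and they asked for the true rate function.

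More recent work considers a whole random metric. Das, Dauvergne and Vir\'ag \cite{DDV} obtained the analog of the speed-$N$ principle for the directed landscape, with an explicit rate function, and anticipated a second principle at the higher speed. In first passage percolation, following \cite{CZ,BGS}, Verges \cite{Ver} proved an LDP for the metric at volume speed. His rate function is the integral of a local cost, whose existence comes from subadditivity. The argument of this cost is an entire limit shape. To our knowledge such a cost has not been computed for any model of first or last passage type.

Here we prove the speed-$N^2$ LDP for the TASEP metric and compute its local cost. This requires the joint large deviations of the currents of all species on a ring, as the number of species tends to infinity. The one-species problem was solved by Derrida and Lebowitz \cite{DL}, and the related five-vertex model by de Gier, Kenyon and Watson \cite{dGKW}. Bethe ansatz results for two species appear in \cite{DE,Can}, and the nested Bethe equations for many species in \cite{AKSS}. We replace the Bethe equations by a single concave maximization problem.

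\subsection{Statement of the Results}
Fix $T\in(0,\infty)$ and let $\mathbb D:=\{(s,\xi;t,\zeta)\in\R^4:0\le s\le t\le T\}$. Let $\mathscr D$ be the space of locally bounded functions on $\mathbb D$, with the topology of locally uniform convergence. The scaled metric is
\[
\dd_N(s,\xi;t,\zeta):=\tfrac1N\,\dd\big(\lfloor Ns\rfloor,\lfloor N\xi\rfloor;\lfloor Nt\rfloor,\lfloor N\zeta\rfloor\big).
\]
Let $\mathscr M\subset\mathscr D$ consist of the continuous $D$ with the following properties.
\begin{enumerate}[label=(M\arabic*)]
\item $D(s,\xi;t,\zeta)\ge(\zeta-\xi)_+$, with equality if $s=t$.
\item $D(s,\xi;t,\zeta)=\min_{\xi'\in\R}\{D(s,\xi;s',\xi')+D(s',\xi';t,\zeta)\}$ for all $s'\in[s,t]$.
\item There is $g\in L^1_{\rm loc}(\R^2)$ such that $D(s,\xi;t,\xi)\le\int_s^tg(s',\xi)ds'$ for a.e.\ $\xi$ and all $s\le t$.
\end{enumerate}
The \textbf{local flux function} of $D\in\mathscr M$ at $q\in(0,T)\times\R$ is the concave function
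\begin{equation}\label{eq:flux}
H^D_q(\rho):=\inf_{v\in\Q}\Big\{\liminf_{\e\downarrow0}\frac{D(q;q+\e(1,v))}{\e}-\rho v\Big\}\ge0,\qquad\rho\in[0,1].
\end{equation}
For the hydrodynamic limit of $\dd_N$ it equals $\chi$.

To define the cost of a flux function, set, for $x,y\ge0$,
\[
B(x,y):=\Li_2(e^{-x-y})-\Li_2(e^{-x})-\Li_2(e^{-y})+\frac{\pi^2}6,
\qquad
U(x,y):=\Big(\frac1{e^x-1}+\frac1{e^y-1}\Big)^{-1}.
\]
Both are continuous and vanish when $xy=0$. Let $\triangle:=\{(a,b)\in[0,1]^2:a+b\le1\}$, and let $L^\infty_+$ be the set of bounded measurable $m:[0,1]\to[0,\infty)$. For $m\in L^\infty_+$, let $\mathscr U(m)$ be the set of $u:\triangle\to\R$ that are nonincreasing in $a$, nondecreasing in $b$, and satisfy $u(1-b,b)=\int_0^bm$. Coordinatewise monotone functions are differentiable a.e.\ \cite{CC}, and we write $\nabla'u:=(-\partial_au,\partial_bu)$. Define
\begin{equation}\label{eq:Lambda}
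\Lambda(m):=\int_\triangle U(\nabla'u_m),\qquad
\text{where $u_m$ maximizes }\int_\triangle B(\nabla'u)\text{ over }u\in\mathscr U(m).
\end{equation}
Theorem~\ref{thm:ring} below shows that this is well defined. Finally, set
\begin{equation}\label{eq:rate}
J(H):=\sup_{m\in L^\infty_+}\Big\{\int_0^1mH-\Lambda(m)\Big\},
\qquad
I(D):=\int_{[0,T]\times\R}J(H^D_q)\,dq\quad\text{for }D\in\mathscr M,
\end{equation}
and $I(D):=\infty$ for $D\notin\mathscr M$.

\begin{theorem}\label{thm:main}
The function $I$ has compact level sets, and the following bounds hold.
\begin{enumerate}[label=(\alph*)]
\item For closed $\mathcal C\subset\mathscr D$, $\ \limsup_{N}N^{-2}\log\Pr(\dd_N\in\mathcal C)\le-\inf_{\mathcal C}I$.
\item For open $\mathcal O\subset\mathscr D$, $\ \liminf_{N}N^{-2}\log\Pr(\dd_N\in\mathcal O)\ge-\inf_{\mathcal O}I$.
\end{enumerate}
\end{theorem}

The formula \eqref{eq:Lambda} comes from an exact result in finite volume. Place the labels $1,\dots,n$ on the ring $\Z/n\Z$, $n\ge3$. At rate one, each bond exchanges its two labels if the left one is larger. The labels $\le k$ form a TASEP with $k$ particles. Let $Y_k(t)$ be the number of its jumps up to time $t$, and set
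\[
\Lambda_n(\gamma):=\lim_{t\to\infty}\frac1t\log\Ex\exp\Big(\sum_{k=1}^{n-1}\gamma_kY_k(t)\Big).
\]
The chain of labels is irreducible \cite{FM}, so this is the Perron--Frobenius eigenvalue of the tilted generator. A \textbf{Gelfand--Tsetlin pattern} for $\gamma$ is a real array $(u_{a,b})$, indexed by integers $a,b\ge0$ with $a+b\le n-1$, such that $u_{n-1-b,b}=n(\gamma_1+\dots+\gamma_b)$ and
\[
x_{a,b}:=u_{a,b}-u_{a+1,b}\ge0,\qquad y_{a,b}:=u_{a,b+1}-u_{a,b}\ge0\qquad(a+b\le n-2).
\]

\begin{theorem}\label{thm:ring}
\begin{enumerate}[label=(\alph*)]
\item Let $\gamma\in(0,\infty)^{n-1}$. A unique pattern maximizes $\sum_{a,b}B(x_{a,b},y_{a,b})$, and for this pattern
\[
\Lambda_n(\gamma)=e^{y_{0,0}}-1.
\]
\item Let $m\in L^\infty_+$. Maximizers in \eqref{eq:Lambda} exist, and they all give the same value $\Lambda(m)\le e^{\|m\|_\infty}-1$. Moreover,
\begin{equation}\label{eq:gamma}
\lim_{n\to\infty}\frac{\Lambda_n(\gamma)}n=\Lambda(m)
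\qquad\text{for}\qquad
n\gamma_k=\frac1n+\fint_{(k-1)/(n-1)}^{k/(n-1)}m .
\end{equation}
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} gives matching bounds for any number of coupled heights. The case of one height is the setting of \cite{OT}. Write $\h_N(t,\zeta):=\frac1N\h(\lfloor Nt\rfloor,\lfloor N\zeta\rfloor)$.

\begin{corollary}\label{cor:heights}
Let $\h^1,\dots,\h^k$ be height processes under the basic coupling, with deterministic initial conditions such that $\h^i_N(0,\cdot)\to f^i$ locally uniformly. Then $(\h^i_N)_{i\le k}$ satisfies an LDP at speed $N^2$, for locally uniform convergence on $[0,T]\times\R$, with good rate function
\[
(h^i)_{i\le k}\longmapsto\inf\big\{I(D):h^i(q)=\inf\nolimits_\xi\{f^i(\xi)+D(0,\xi;q)\}\text{ for all }i,q\big\}.
\]
\end{corollary}

\begin{remark}
For $\theta>0$, the pattern with $e^{x_{a,b}}=1+\frac\theta{a+1}$ and $e^{y_{a,b}}=1+\frac\theta{b+1}$ solves the critical point equations \eqref{eq:EL} below. Hence $\Lambda_n(\gamma)=\theta$ when $e^{n\gamma_k}=(1+\frac\theta k)(1+\frac\theta{n-k})$. For $n=3$ this agrees with the directly computed relation $(\Lambda_3+1)(\Lambda_3+2)=e^{\gamma_1+\gamma_2}(e^{\gamma_1}+e^{\gamma_2})$.
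\end{remark}

\subsection{A heuristic of Theorems~\ref{thm:main} and~\ref{thm:ring}}
Near a typical point $q$, a metric $D$ looks homogeneous, with flux function $H^D_q$. Lowering a metric is free at speed $N^2$, because it suffices to remove marks along finitely many curves. The local cost should therefore be that of sustaining a current of at least $H^D_q(\rho)$ at every density $\rho$ simultaneously. A ring with $n$ labels carries the TASEPs of all densities $k/n$ under the basic coupling. This suggests the Legendre transform in \eqref{eq:rate}.

To compute $\Lambda_n$, we represent the sorting moves by divided difference operators, twisted by a function $\phi$. Their sum telescopes and produces the eigenvalue $\phi'(1)$, for a tilt $\gamma$ given by Hankel determinants of $\phi$. Recovering $\phi$ from $\gamma$ is the concave problem in Theorem~\ref{thm:ring}(a). The answer sits at one corner of the pattern, where the continuum limit does not see it. A conservation law spreads it over each row, and an entropy inequality prevents it from concentrating.

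Several ideas come from earlier work. The scheme of Section~\ref{sect:pfmain}, which differentiates the metric, proves a one-sided estimate and then plants cheap paths, follows \cite{Ver}. Assembling compatible configurations, as in Lemma~\ref{lem:unroll}, goes back to \cite{CZ,BGS}. The link between the multi-species TASEP and affine permutations is due to Lam \cite{Lam}. Lemma~\ref{lem:eigen} is a direct version of the Pieri and rectangle factorization rules in the $K$-homology of the affine Grassmannian \cite{LSS,IIM,Tak}. In the homological case, Givental's critical point problem \cite{Giv} was related to totally positive Toeplitz matrices by Rietsch \cite{Rie}, and these matrices were related to Perron--Frobenius theory in \cite{LT}. The function $B$ and similar determinants occur in the $q\to1$ limit of $q$-Whittaker processes \cite{BCF}.

\subsection*{Outline}
Section~\ref{sect:prop} collects properties of $\dd$, $J$ and $H^D$. Section~\ref{sect:pfmain} reduces Theorem~\ref{thm:main} to Propositions~\ref{prop:up} and~\ref{prop:lw}, on homogeneous deviations. Section~\ref{sect:homog} derives these from Theorem~\ref{thm:ring}. That theorem is proved in Sections~\ref{sect:exact}--\ref{sect:limit}, which do not use Sections~\ref{sect:prop}--\ref{sect:homog}.

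\subsection*{Convention}
Time is the first coordinate and is drawn vertically. The symbol $\fint$ denotes an average, and $C$ is a constant that may change from line to line. We write $\psi(\lambda):=\lambda\log\lambda-\lambda+1$ and $\overline\psi(\lambda):=\psi(\lambda\vee1)$.

\section{Properties of the Functions $\dd$, $J$ and $H^D$}\label{sect:prop}

A \textbf{path} is a finite concatenation of upward segments in $\R\times\Z$ and horizontal unit steps. Its \textbf{cost} $c$ is the number of steps to the right plus the number of marks on its segments. A segment includes its upper endpoint and excludes its lower one. The least cost of a path from $(s,x)$, as a function of the endpoint, starts from the wedge and evolves by \eqref{eq:update}. It therefore equals $\dd(s,x;\cdot)$.

Consider a path from $(s,x)$ to $(t,y)$ with $\mathsf s$ steps. It stays within the sites $[y-c,x+c]$, and
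\begin{equation}\label{eq:steps}
c_\rho:=c-\rho(y-x)\ge\min\{\rho,1-\rho\}\,\mathsf s,\qquad\rho\in[0,1].
\end{equation}
The quantity $c_\rho$ is affine in $\rho$ and additive under concatenation. Events that bound the costs of paths from below are increasing in $\omega$. By the Harris inequality \cite{LP}, the probability of an intersection of such events is at least the product of their probabilities.

The metric $\dd$ satisfies (M1) and (M2) with integer positions. These two properties imply the triangle inequality. They also imply that $\dd$, and every $D\in\mathscr M$, is nonincreasing in its first two variables, nondecreasing in its last two, and $1$-Lipschitz in each position.

Let $\mathscr H$ be the set of concave Lipschitz functions on $[0,1]$ that vanish at $0$ and $1$. For $H\in\mathscr H$ and $t\ge0$, put $L_H(t,\xi):=\max_\rho\{H(\rho)t+\rho\xi\}$. For compact $V\subset[0,\infty)\times(0,1)$, let $H[V]\in\mathscr H$ be the least nonnegative concave function with $H[V](\rho)\ge\kappa$ for all $(\kappa,\rho)\in V$. Then
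\begin{equation}\label{eq:LV}
L_{H[V]}(t,\xi)=\xi_+\vee\max_{(\kappa,\rho)\in V}(\kappa t+\rho\xi).
\end{equation}

\begin{lemma}\label{lem:J}
On nonnegative concave functions, $J$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item It is convex and nondecreasing. If $H_k\uparrow H$ on $(0,1)$, then $J(H_k)\uparrow J(H)$.
\item $J(H)\ge\overline\psi(\frac12\sup H)$ and $J(\lambda\chi)\le\overline\psi(\lambda)$. In particular, $J$ is finite on $\mathscr H$.
\item If compact sets $V_j$ converge to $V$ in Hausdorff distance, then $\limsup_jJ(H[V_j])\le J(H[V])$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate from \eqref{eq:rate}. For the first bound in (b), optimize over constant $m$, using $\Lambda(m)\le e^m-1$ and $\int H\ge\frac12\sup H$. For the second, run the $n$ clocks of the ring at rate $\lambda\ge1$. The relative entropy per unit time is $n\psi(\lambda)$, and the mean of $Y_k(t)/t$ tends to $\lambda k(n-k)/(n-1)$. The entropy inequality and \eqref{eq:gamma} give $\Lambda(m)\ge\lambda\int m\chi-\psi(\lambda)$. The case $\lambda<1$ follows by monotonicity.

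For (c), note that $H[V_j]\le H[V]+\lambda_j\chi$ with $\lambda_j\to0$. The function $\lambda\mapsto J(H[V]+\lambda\chi)$ is finite, convex and nondecreasing on $[0,\infty)$, hence continuous at $0$.
\end{proof}

\begin{lemma}\label{lem:D}
Let $D\in\mathscr M$. There are continuous, a.e.\ differentiable functions $f_1,f_2,\ldots\in W^{1,1}_{\rm loc}(\R^2)$ with the following properties. Each $f_i$ is nondecreasing in time, has $\partial_tf_i=0$ for $t\notin[0,T]$, and has $\partial_\xi f_i$ in a compact subset of $(0,1)$. Moreover,
\[
D(p;q)=\sup_i\{f_i(q)-f_i(p)\},
\]
and for a.e.\ $q\in[0,T]\times\R$ the functions $H^k_q:=H[\{\nabla f_1(q),\dots,\nabla f_k(q)\}]$ increase to $H^D_q$ on $(0,1)$.
\end{lemma}
\begin{proof}
For $p=(s,\xi)$ let $F_p(t,\zeta):=D(p;(t\vee s)\wedge T,\zeta)$. This function is nondecreasing in both variables and $1$-Lipschitz in $\zeta$. It satisfies $F_p(q')-F_p(q)\le D(q;q')$, with equality if $p=q$. By (M3), it is absolutely continuous in $t$ for a.e.\ $\zeta$, with derivative at most $|g|$. Let $(f_i)$ enumerate the functions $(1-2\eta)F_p(t,\zeta)+\eta\zeta$, where $\eta\in\Q\cap(0,\frac12)$ and $p$ runs over a countable dense set. Together with (M1), this gives all assertions except the last.

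Fix $v\in\Q$ and let $g_v:=\sup_i\nabla f_i\cdot(1,v)$, so that $|g_v|\le|g|+|v|$. Where all $f_i$ are differentiable, the lower limit in \eqref{eq:flux} is at least $g_v(q)$. On a.e.\ line of direction $(1,v)$ all $f_i$ are absolutely continuous, so
\[
D(q;q+\e(1,v))\le\int_0^\e g_v(q+s(1,v))ds.
\]
By Lebesgue differentiation on these lines, the lower limit equals $g_v(q)$ a.e. It is also at least $v_+$, so by \eqref{eq:LV} it equals $\sup_kL_{H^k_q}(1,v)$. Legendre duality completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sect:pfmain}

For $H\in\mathscr H$, let $\mathcal A_n(H,\e)$ be the event that every path contained in $[0,n]^2$, say from $p$ to $q$, has cost at least $L_H(q-p)-\e n$.

\subsection{Upper bound}
The following estimate is proved in Section~\ref{sect:homog}.

\begin{proposition}\label{prop:up}
For $H\in\mathscr H$, $\ \lim_{\e\downarrow0}\limsup_{n}n^{-2}\log\Pr(\mathcal A_n(H,\e))\le-J(H)$.
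\end{proposition}

Let $\mathbb D_0\subset\mathbb D$ consist of the points with times in $T\Q$ and positions in $\Q$. By restriction, we regard $\dd_N$ and the elements of $\mathscr M$ as points of the compact product space $\mathscr K:=[0,\infty]^{\mathbb D_0}$. The two topologies are related as follows.
\begin{itemize}
\item[(T)] If $\mathcal O$ is a neighborhood of $D\in\mathscr M$ in $\mathscr D$, then $D$ has a neighborhood $O$ in $\mathscr K$ such that $\mathscr M\cap O\subset\mathcal O$, and $\{\dd_N\in O\}\subset\{\dd_N\in\mathcal O\}$ for large $N$.
\end{itemize}
Indeed, $D$ is continuous, and by monotonicity a metric is sandwiched between its values on a fine grid. If $[s,t]$ contains no grid time, the lower bound comes from (M1). For $D\in\mathscr K$ define the lower semicontinuous function
\[
\widetilde I(D):=-\inf_{O\ni D\text{ open in }\mathscr K}\ \limsup_{N\to\infty}N^{-2}\log\Pr(\dd_N\in O).
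\]

\begin{lemma}\label{lem:local}
If $\widetilde I(D)<\infty$, then $D\in\mathscr M$ and $\widetilde I(D)\ge I(D)$.
\end{lemma}
\begin{proof}
\textbf{Step 1, regularity.} Let $\mu_N:=N^{-2}\sum_{z\in\omega}\delta_{z/N}$. We use the Sanov theorem for Poisson processes \cite{Leo}: in the vague topology, $\mu_N$ satisfies an LDP at speed $N^2$, with a good rate function that is finite only on absolutely continuous measures. Consider its level set at height $\widetilde I(D)+1$. Given any neighborhood of this set and any neighborhood of $D$, for infinitely many $N$ the pair $(\mu_N,\dd_N)$ lies in their product with positive probability. Hence, along a subsequence, there are configurations of marks with $\dd_N\to D$ in $\mathscr K$ and $\mu_N\to g\,dt\,d\xi$, for some $g\in L^1_{\rm loc}$.

We have $\dd(s,x;t,x)\le j+\omega((s,t]\times\{x+j\})$ for $j\ge0$. Averaging over $0\le j<\delta N$ gives
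\[
\dd_N(s,\xi;t,\xi)\le\delta+\delta^{-1}\int_{[s,t]\times[\xi,\xi+\delta]}g+o(1),
\]
locally uniformly. By monotonicity and the triangle inequality, $\dd_N$ is asymptotically equicontinuous. It thus converges locally uniformly to a continuous extension of $D$. Properties (M1) and (M2) pass to the limit, since the minimizers in (M2) stay bounded. Summing the case $j=0$ over $x$ gives $\int_AD(s,\xi;t,\xi)d\xi\le\int_{[s,t]\times A}g$ for every bounded interval $A$. This implies (M3).

\textbf{Step 2, localization.} Fix $k,r<\infty$ and $\delta>0$. With the notation of Lemma~\ref{lem:D}, let $\varphi(q):=J(H^k_q)\wedge r$ on $W:=(0,T)\times(-r,r)$. Almost every $q$ is a Lebesgue point of $\varphi$ at which $f_1,\dots,f_k$ are differentiable. For such $q$, choose $\e_q>0$ so that the upper limit in Proposition~\ref{prop:up}, for $(H^k_q,\e_q)$, is at most $-\varphi(q)+\delta$. By \eqref{eq:LV} and (M1), every small enough closed square $R\subset W$ with center $q$ and side $\ell$ satisfies
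\[
D(p;p')\ge L_{H^k_q}(p'-p)-\tfrac13\e_q\ell\quad(p,p'\in R),\qquad\varphi(q)\ge\fint_R\varphi-\delta .
\]
Vitali's covering theorem gives finitely many disjoint such squares with $\sum_R\int_R\varphi\ge\int_W\varphi-\delta$.

Suppose that $|\dd_N-D|\le\frac13\min_R\e_q\ell$ for all pairs of points in $W$. For large $N$, a translate of $\mathcal A_{\lfloor N\ell\rfloor-1}(H^k_q,\e_q)$ then occurs in each $NR$. Here non-integer times are handled by monotonicity. These events are independent. By (T), $\widetilde I(D)\ge\int_W\varphi-\delta(1+2|W|)$. Let $\delta\downarrow0$ and then $r,k\uparrow\infty$, using Lemma~\ref{lem:J}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $\alpha<\inf_{\mathcal C}I$. Every $D\in\mathscr K$ has a neighborhood $O$ with
\[
\limsup_NN^{-2}\log\Pr(\dd_N\in\mathcal C,\ \dd_N\in O)\le-\alpha .
\]
This follows from (T) if $D\in\mathscr M\setminus\mathcal C$, and from Lemma~\ref{lem:local} otherwise. Finitely many of these neighborhoods cover $\mathscr K$.
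\end{proof}

\subsection{Lower bound}
The counterpart of Proposition~\ref{prop:up}, also proved in Section~\ref{sect:homog}, is the following.

\begin{proposition}\label{prop:lw}
For $H\in\mathscr H$ and $\e>0$, $\ \liminf_nn^{-2}\log\Pr(\mathcal A_n(H,\e))\ge-J(H)$.
\end{proposition}

Fix $D$ with $I(D)<\infty$. Let $\mathcal G_N(r,\e)$ be the event that $\dd(Np;Nq)\ge N(D(p;q)-\e)$ for all time-ordered $p,q\in[0,T]\times([-r,r]\cap\frac1N\Z)$.

\begin{lemma}\label{lem:onesided}
For all $r,\e>0$, $\ \liminf_NN^{-2}\log\Pr(\mathcal G_N(r,\e))\ge-I(D)$.
\end{lemma}
\begin{proof}
Let $M$ be the maximum of $D$ over pairs in $[0,T]\times[-r,r]$. Only paths of cost at most $MN$ can violate $\mathcal G_N(r,\e)$. They make $O(N)$ steps and stay within distance $(r+M)N$ of the time axis. By Dini's theorem, choose $k$ such that $\max_{i\le k}\{f_i(q)-f_i(p)\}\ge D(p;q)-\e/3$ for these pairs.

Take a small $\delta$ with $T/\delta\in\Z$, and let $f^\delta_i$ be a mollification of $f_i$ at scale $\delta$. Tile $[0,T]\times\R$ by squares $R$ of side $\delta$, and keep those that meet $\{|\xi|\le r+M\}$. Let $R^+$ and $R^{++}$ be the concentric closed squares of sides $\delta+2\delta^2$ and $5\delta$. Put
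\[
V_R:=\{\nabla f^\delta_i(q):q\in R^+,\ i\le k\}.
\]
We claim that
\begin{equation}\label{eq:riemann}
\limsup_{\delta\downarrow0}\sum_R|R^+|\,J(H[V_R])\le I(D).
\end{equation}
Let $R(q)$ be the square containing $q$. If $q$ is a Lebesgue point of all the gradients, then $V_{R(q)}\to\{\nabla f_i(q)\}_{i\le k}$. Lemma~\ref{lem:J}(c) thus gives $\limsup_\delta J(H[V_{R(q)}])\le J(H^D_q)$ a.e.

Next, let $\kappa:=\max_{i\le k}\partial_tf_i$, so that $\kappa(q)\le\sup H^D_q$ a.e.\ on $[0,T]\times\R$. By Lemma~\ref{lem:J}(b) and $I(D)<\infty$, the function $\overline\psi(C\kappa)$ is locally integrable for each $C$. The slopes $\partial_\xi f^\delta_i$ stay away from $0$ and $1$. Hence Lemma~\ref{lem:J}(b) and Jensen's inequality give
\[
J(H[V_R])\le\overline\psi\Big(C\fint_{R^{++}}\kappa\Big)\le\fint_{R^{++}}\overline\psi(C\kappa).
\]
The right side, with $R=R(q)$, is uniformly integrable in $q$ as $\delta\downarrow0$. The reverse Fatou lemma now proves \eqref{eq:riemann}.

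Fix $\e'>0$. Consider the event that, for each $R$, every path in $NR^+$ from $Np$ to $Nq$ has cost at least $N(L_{H[V_R]}(q-p)-\e')$. By Proposition~\ref{prop:lw} and the Harris inequality, its probability is at least $\exp(-N^2\sum_R|R^+|J(H[V_R])-o(N^2))$. By \eqref{eq:LV}, $L_{H[V_R]}(q-p)\ge f^\delta_i(q)-f^\delta_i(p)$ for all $i\le k$.

Cut a potentially violating path at the times in $N\delta\Z$ and after every $\lfloor N\delta^2\rfloor$ steps. Each piece lies in some $NR^+$, and the number of pieces is bounded by a constant $C_\delta$. On our event, summing over the pieces bounds the cost below by $N(f^\delta_i(q)-f^\delta_i(p)-C_\delta\e')$, where $Np,Nq$ are now the endpoints of the whole path. For small $\delta$, and then small $\e'$, this implies $\mathcal G_N(r,\e)$.
\end{proof}

We next lower one distance to its target without spoiling the other lower bounds.

\begin{lemma}\label{lem:plant}
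Let $(p;q)\in\mathbb D$, let $r$ be large enough in terms of $p,q,D$, and let $\e>0$. For large $N$ there is a deterministic path $\Gamma$ of duration at most $NT$ with the following property. From any $\omega\in\mathcal G_N(r,\e)$ one can delete marks on $\Gamma$ so that the resulting configuration lies in $\mathcal G_N(r,4\e)$ and satisfies $\dd_N(p;q)\le D(p;q)+\e$.
\end{lemma}
\begin{proof}
We may assume that $p$ and $q$ have different times. By (M2), there are points $p=p_0,p_1,\dots,p_K=q$ at equally spaced times with $D(p_i;p_j)=D(p;p_j)-D(p;p_i)$ for $i\le j$. By (M1), their positions are bounded independently of $K$. We take $r$ larger than this bound.

Let $\Gamma$ start at $o:=\lfloor Np\rfloor$ and go from $\lfloor Np_j\rfloor$ to $\lfloor Np_{j+1}\rfloor$ first vertically and then horizontally. Put $\varphi:=ND(p;p_j)$ on the segment that starts at $\lfloor Np_j\rfloor$, and $\varphi:=ND(p;q)$ at the end of $\Gamma$. By (M1), the number of right steps of $\Gamma$ between two such points $z,z'$ is at most $\varphi(z')-\varphi(z)+K$. By uniform continuity we can fix $K$ such that, for large $N$ and time-ordered marks $z,z'$ on $\Gamma$,
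\begin{equation}\label{eq:geo}
\varphi(z')-\varphi(z)\ge N\big(D(z/N;z'/N)-\e/2\big).
\end{equation}

Examine the marks on $\Gamma$ in order of time. Delete $z$ if the current distance from $o$ to the point just below $z$ is at least $\varphi(z)$. Let $\dd'$ be the resulting metric. A retained mark has $\dd'(o;z)\le\varphi(z)+1$. Following $\Gamma$ from the last retained mark, or from $o$ if there is none, gives
\[
\dd'(o;z)\le\varphi(z)+K+1
\]
for every mark $z$ on $\Gamma$ and for the end of $\Gamma$. This proves the required upper bound.

A deleted mark has $\dd'(o;z')\ge\varphi(z')$. For time-ordered deleted marks $z,z'$, the triangle inequality and \eqref{eq:geo} therefore give
\[
\dd'(z;z')\ge\dd'(o;z')-\dd'(o;z)\ge N\big(D(z/N;z'/N)-\e\big).
\]
A path that meets no deleted mark keeps its cost. Split any other path at its first and last deleted marks. The first part loses one unit of cost, and the last part loses nothing. Apply $\omega\in\mathcal G_N(r,\e)$ to these two parts and the last display to the middle part. By the triangle inequality for $D$, the total error is at most $3\e N+1\le4\e N$.
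\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $D\in\mathcal O$ with $I(D)<\infty$. By (T), there are $k$ points of $\mathbb D_0$ and $\e>0$ such that, for large $N$, $|\dd_N-D|\le2\e$ at these points implies $\dd_N\in\mathcal O$. Put $\mathcal G:=\mathcal G_N(r,4^{-k}\e)$ with $r$ large, and apply Lemma~\ref{lem:plant} $k$ times. Later deletions preserve earlier upper bounds. Thus every $\omega\in\mathcal G$ can be brought into $\{\dd_N\in\mathcal O\}$ by deleting marks on a fixed union of segments, of total length at most $kTN$. Let $\mathsf n$ be the number of marks on this union.

Delete each of these marks independently with probability $\frac12$. The resulting law has density at most $e^{kTN}$ with respect to $\Pr$. Hence, for every $\delta>0$,
\[
e^{kTN}\Pr(\dd_N\in\mathcal O)\ge\Ex\big[2^{-\mathsf n};\mathcal G\big]\ge2^{-\delta N^2}\big(\Pr(\mathcal G)-\Pr(\mathsf n>\delta N^2)\big).
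\]
Since $N^{-2}\log\Pr(\mathsf n>\delta N^2)\to-\infty$, Lemma~\ref{lem:onesided} gives (b).
\end{proof}

Part (b) and Lemma~\ref{lem:local} show that $I$ and $\widetilde I$ have the same level sets. These are compact in $\mathscr K$ and contained in $\mathscr M$, hence compact in $\mathscr D$ by (T). This completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:heights}]
Restricting the infimum over $\xi$ to $[-r,r]$ gives a continuous map of $D$. By (M1) and monotonicity, this restriction changes the result on $[0,T]\times[-r_0,r_0]$ by at most
\[
E_r(D):=\max\{D(0,r;T,r_0),\ D(0,-r;T,-r_0)-(r-r_0)\}.
\]
The same holds in \eqref{eq:envelope}, up to $o(1)$. If $E_r(\dd_N)>\e$, then each of the first $\e N-O(1)$ particles, or holes, of a wedge makes at least $(r-r_0)N-O(1)$ jumps by time $NT$. Their jumps are dominated by independent unit-rate Poisson processes. So the probability is at most $\exp(-\e TN^2\overline\psi(\frac{r-r_0}T)+o(N^2))$. The truncated maps thus give exponentially good approximations as $r\to\infty$. By Theorem~\ref{thm:main}(b), the same estimate shows that $E_r\to0$ uniformly on the level sets of $I$. These are the hypotheses of the extended contraction principle \cite[Theorem~4.2.23]{DZ}.
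\end{proof}

\section{Homogeneous Deviations: Proof of Propositions~\ref{prop:up} and~\ref{prop:lw}}\label{sect:homog}

Fix $m\in L^\infty_+$ and let $\gamma$ be as in \eqref{eq:gamma}. In this section $C$ depends only on $m$. Write $\Lambda_n:=\Lambda_n(\gamma)$ and $\langle G\rangle:=\sum_k\gamma_kG(k/n)$. A nonnegative concave $G$ has total variation at most $2\sup G$, so $|\langle G\rangle-\int mG|\le Cn^{-1}\sup G$.

The \textbf{periodic marks} are obtained by extending the marks at the sites $0,\dots,n-1$ with period $n$. They drive the ring. For periodic marks, let $G_t(\rho)$ be the infimum of $c_\rho$ over all paths from time $0$ to time $t$. It is concave in $\rho$ and superadditive in time. Vertical paths show that $0\le G_t\le\mathsf n_t/n$, where $\mathsf n_t$ is the number of marks per period in $(0,t]$.

Lift the TASEP of labels $\le k$ to a height function $\h$ on $\Z$ with $\h(0,0)=0$. The function $x\mapsto\h(t,x)-kx/n$ is periodic with oscillation at most $n$, and its average increases by $Y_k(t)/n$ during $(0,t]$. By \eqref{eq:envelope}, $|Y_k(t)/n-G_t(k/n)|\le3n$ for every initial state. Consequently,
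\begin{equation}\label{eq:sandwich}
\log\Ex e^{n\langle G_t\rangle}\le t\Lambda_n\le\log\Ex e^{n\langle G_t\rangle}+Cn^2\qquad\text{for all }t>0.
\end{equation}
The first inequality follows by superadditivity over independent time blocks of length $t$. The second holds because the spectral radius of a nonnegative matrix is at most its largest row sum.

Both proofs below use the following observation. For any integer $z$,
\begin{equation}\label{eq:strips}
\text{a path with at most $\ell$ steps lies in an $n\Z$-translate of $[z,z+n-1]$ or of $[z-\ell,z+\ell]$.}
\end{equation}

\subsection{Upper bound}
\begin{proof}[Proof of Proposition~\ref{prop:up}]
Fix an integer $K$, and let $\ell:=\lfloor n/(4K)\rfloor$ and $P:=\Pr(\mathcal A_n(H,\e))$. For an interval of sites $S$, let $\mathcal B(S)$ be the event that all paths in $[0,n]\times S$ satisfy the inequality defining $\mathcal A_n(H,\e)$. The interval $[0,n]$ contains $K$ disjoint translates of $[-\ell,\ell]$, so by independence $\Pr(\mathcal B([-\ell,\ell]))\ge P^{1/K}$. Also $\Pr(\mathcal B([0,n-1]))\ge P$. Each of these two events has the same probability for periodic marks. By the Harris inequality, for periodic marks both occur with probability at least $P^{1+1/K}$.

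Suppose they do, and take a path from time $0$ to time $n$ with $\mathsf s$ steps. Cut it into at most $1+\mathsf s/\ell$ pieces as in \eqref{eq:strips}. For large $n$ this gives $c_\rho\ge nH(\rho)-\e n-5K\e\mathsf s$. By \eqref{eq:steps},
\[
(1+5K\sqrt\e)\,c_\rho\ge n(H(\rho)-\e),\qquad\rho\in[\sqrt\e,1-\sqrt\e].
\]
For the remaining $\rho$ we use $c_\rho\ge0$ and $H(0)=H(1)=0$. Thus $G_n\ge n(H-\eta)$ on $[0,1]$, where $\eta\to0$ as $\e\downarrow0$ for fixed $K$. Now \eqref{eq:sandwich} gives
\[
n\Lambda_n\ge n^2(\langle H\rangle-C\eta)+(1+1/K)\log P .
\]
Let $n\to\infty$, $\e\downarrow0$ and $K\to\infty$ in this order, and optimize over $m$.
\end{proof}

\subsection{Lower bound}
Call $(\Phi,\beta)\in L^1[0,1]\times[0,\infty)$ \textbf{feasible} if there are $H\in\mathscr H$ with $H\ge\Phi$, an integer $\tau\ge1$ and $A<\infty$ such that the following holds for all $N$. With probability at least $e^{-\beta\tau N-A}$, every path that crosses $[0,\tau]\times[0,N]$ from bottom to top, staying inside it, has $c_\rho\ge\tau H(\rho)$ for all $\rho$. Here the marks are the original, independent ones.

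The pair $(0,0)$ is feasible. Stacking slabs in time shows that rational convex combinations of feasible pairs are feasible. Hence the closure $\mathscr F$ of the set of feasible pairs in $L^1\times\R$ is convex.

\begin{lemma}\label{lem:unroll}
For every $m\in L^\infty_+$, $\ \Lambda(m)\le\sup_{(\Phi,\beta)\in\mathscr F}\{\int m\Phi-\beta\}$.
\end{lemma}
\begin{proof}
We may assume $\Lambda(m)>0$. Fix a large integer $K$, let $n$ be a large multiple of $4K^3$, and put
\[
\tau:=Kn,\qquad\ell:=n/(4K),\qquad\ell':=n/K^3,\qquad\mathcal R:=\{\tfrac1K,\dots,\tfrac{K-1}K\}.
\]

\textbf{Step 1, selecting a pattern of growth.} Work with periodic marks. Let $c_0:=\|m\|_\infty+1$ and $M:=e^{c_0+1}$. Let $\mathcal E$ be the event that $\mathsf n_\tau\le M\tau n$ and $\mathsf n_{j+1}-\mathsf n_j\le\ell'^2$ for $0\le j<\tau$. We have $n\langle G_\tau\rangle\le c_0\mathsf n_\tau$ and $\Ex[e^{c_0\mathsf n_\tau};\mathsf n_\tau>M\tau n]\le1$. The second condition in $\mathcal E$ fails with probability at most $e^{-c_Kn^2\log n}$, for some $c_K>0$. So $\mathcal E^c$ contributes at most $2$ to $\Ex e^{n\langle G_\tau\rangle}$. By \eqref{eq:sandwich}, this contribution is negligible when $K$ is large.

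For $\rho\in\mathcal R$, let $F^\rho(t,y)\in\frac1K\Z$ be the least value of $c_\rho$ over paths from time $0$ to $(t,y)$. It is nondecreasing in $t$, and periodic and $1$-Lipschitz in $y$. It vanishes at $t=0$ and has $\min_yF^\rho(\tau,y)=G_\tau(\rho)$. Every path from $p$ to $q$ satisfies
\begin{equation}\label{eq:sub}
c_\rho\ge F^\rho(q)-F^\rho(p).
\end{equation}
On $\mathcal E$, among any $\ell'$ consecutive sites one has at most $\ell'$ marks in $(j,j+1]$. Hence $F^\rho(j+1,y)-F^\rho(j,y)\le2\ell'$.

Partition $\mathcal E$ according to the values of the $F^\rho$ at integer times up to $\tau$ and at sites in $\ell'\Z$. For fixed $K$ there are $e^{O(n\log n)}$ classes. For two configurations in the same class, the functions $F^\rho$ differ by at most $4\ell'$ on $[0,\tau]\times\Z$. Let $\mathcal P$ be the class that contributes most to $\Ex e^{n\langle G_\tau\rangle}$, and write its probability as $P=e^{-\beta_*\tau n}$. Let $F^\rho_*$ and $G_*$ be the functions $F^\rho$ and $G_\tau$ of one configuration in $\mathcal P$. Put
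\[
H_*:=H[\{(G_*(\rho)/\tau,\rho):\rho\in\mathcal R\}].
\]
On $\mathcal P$, the functions $G_\tau/\tau$ and $H_*$ are concave, take values in $[0,M]$, and differ by at most $4\ell'/\tau$ on $\mathcal R$. Hence $\langle G_\tau\rangle\le\tau(\int mH_*+C/K)$. By \eqref{eq:sandwich} and \eqref{eq:gamma}, we can fix $n$ so large that
\begin{equation}\label{eq:beta}
\Lambda(m)\le\int mH_*-\beta_*+C/K .
\end{equation}
In particular $\beta_*\le C$.

\textbf{Step 2, unrolling the ring.} Let $\mathcal B(S)$ now be the event that every path in $[0,\tau]\times S$, from $p$ to $q$, has $c_\rho\ge F^\rho_*(q)-F^\rho_*(p)-8\ell'$ for all $\rho\in\mathcal R$. If $S$ has at most $n$ sites, the probability of $\mathcal B(S)$ is the same for periodic and independent marks, and is invariant under $S\mapsto S+n$. By \eqref{eq:sub}, all these events occur on $\mathcal P$. One period contains $K$ disjoint intervals of $2\ell+1$ sites, whose events are independent. So for some $z\in[0,n-1]$,
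\[
\Pr(\mathcal B([z-\ell,z+\ell]))\ge P^{1/K},\qquad\Pr(\mathcal B([z,z+n-1]))\ge P .
\]
Return to independent marks. By the Harris inequality, the translates of these two events by $jn$, $-1\le j\le N/n$, all occur with probability at least $P^{(1+1/K)(N/n+2)}$. In that case cut a crossing path of $[0,\tau]\times[0,N]$ as in \eqref{eq:strips}. Using \eqref{eq:steps}, we get
\[
c_\rho\ge G_*(\rho)-8\ell'(1+\mathsf s/\ell)\ge G_*(\rho)-8\ell'-\tfrac{32}Kc_\rho,\qquad\rho\in\mathcal R .
\]
Thus $c_\rho/\tau\ge(G_*(\rho)/\tau-C/K)_+$ on $\mathcal R$. The function $\rho\mapsto c_\rho/\tau$ is affine and nonnegative, so it dominates the least nonnegative concave majorant of these values. That majorant lies in $\mathscr H$ and is at least $H_*-C/K$. Therefore $(H_*-C/K,\,(1+1/K)\beta_*)$ is feasible. Combine this with \eqref{eq:beta} and let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lw}]
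We first show that $(H,J(H))\in\mathscr F$. Otherwise the Hahn--Banach theorem gives $m\in L^\infty$ and $\lambda\in\R$ with
\[
\int mH-\lambda J(H)>\sup_{(\Phi,\beta)\in\mathscr F}\Big\{\int m\Phi-\lambda\beta\Big\}.
\]
The set $\mathscr F$ is stable under decreasing $\Phi$ and increasing $\beta$, so $m\ge0$ and $\lambda\ge0$. Since $\beta\ge0$, a small increase of $\lambda$ preserves the inequality. We may thus normalize $\lambda=1$. Lemma~\ref{lem:unroll} then gives $\int mH-\Lambda(m)>J(H)$, which contradicts \eqref{eq:rate}.

Hence there are feasible pairs, with associated functions $H_j\in\mathscr H$ and heights $\tau_j$, such that $\beta_j\to J(H)$ and $\|(H-H_j)_+\|_1\to0$. In fact $(H-H_j)_+\to0$ uniformly. Near the endpoints this holds because $H_j\ge0$. Any other $\rho$ has points close to it on both sides where $H-H_j$ is bounded above by a small number, and we use the concavity of $H_j$.

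Fix a large $j$ with $H_j\ge H-\e/2$, and stack $\lceil n/\tau_j\rceil$ independent slabs of width $n$. A path in $[0,n]^2$ of duration $t$ crosses at least $t/\tau_j-2$ of them. So with probability at least $e^{-\beta_jn^2-O(n)}$, every such path has $c_\rho\ge(t-2\tau_j)H_j(\rho)$ for all $\rho$. For large $n$ this implies $\mathcal A_n(H,\e)$. Let $n\to\infty$ and then $j\to\infty$.
\end{proof}

\section{Exact Solution: Proof of Theorem~\ref{thm:ring}(a)}\label{sect:exact}

\subsection{The maximizing pattern}
For $x,y>0$,
\[
\partial_xB=\log\frac{1-e^{-x-y}}{1-e^{-x}}>0,\qquad\partial_x^2B<0,\qquad\det\nabla^2B=\frac1{e^{x+y}-1}>0 .
\]
Thus $B$ is bounded, concave and nondecreasing on the closed quadrant. In the open quadrant it is strictly concave and strictly increasing. We call $\{a+b=r\}$ the row $r$ of a pattern. Set $v_{a,b}:=e^{u_{a,b}-u_{0,0}}$, with the conventions $v_{-1,b}:=\infty$ and $v_{a,-1}:=0$.

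\begin{lemma}\label{lem:max}
The maximizing pattern is unique, is continuous in $\gamma\in(0,\infty)^{n-1}$, and has all $x_{a,b},y_{a,b}>0$. For $a+b\le n-2$,
\begin{equation}\label{eq:EL}
\frac{(1-v_{a+1,b}/v_{a,b})(1-v_{a,b-1}/v_{a,b})}{1-v_{a+1,b-1}/v_{a,b}}
=\frac{(1-v_{a,b}/v_{a-1,b})(1-v_{a,b}/v_{a,b+1})}{1-v_{a,b}/v_{a-1,b+1}} .
\end{equation}
\end{lemma}
\begin{proof}
A maximizer exists by compactness. Suppose $x_{a,b}y_{a,b}=0$, with $a+b$ as large as possible. The sum $x_{a,b}+y_{a,b}$ equals either $n\gamma_{b+1}$ or $x_{a,b+1}+y_{a+1,b}$, so it is positive. Move the pattern linearly toward one with all gaps positive. The term $B(x_{a,b},y_{a,b})$ has initial slope $+\infty$, and by concavity no term has slope $-\infty$. This contradicts maximality.

So all maximizers are interior, where the Hessian is negative definite. This gives uniqueness, and continuity by the implicit function theorem. Setting the derivative in $u_{a,b}$ to zero gives \eqref{eq:EL}.
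\end{proof}

\subsection{Hankel determinants}
Let $\phi(z)=1+\sum_{r\ge1}\phi_r(z-1)^r$ be a polynomial. Define
\[
\mathsf D_a[g]:=(-1)^{a(a-1)/2}\det\big[\Res_{z=1}z^{i+j}g(z)\big]_{i,j=0}^{a-1},
\qquad
\sigma_{a,b}:=\mathsf D_a\Big[\frac{z^b\phi(z)}{(z-1)^{a+b}}\Big].
\]
Define $\sigma^\pm_{a,b}$ in the same way, with $z^{b\pm1}$ in place of $z^b$. All three quantities equal $1$ if $a=0$ or $b=0$. We set them to zero if $a=-1$ or $b=-1$, which agrees with the definition when $a\ge1$. They are polynomials in $\phi_1,\dots,\phi_{a+b-1}$. For $\phi=1$, taking the residue at infinity gives $\sigma_{a,b}=1$, and replacing $\phi$ by the Taylor polynomial of $z^{\mp1}$ does the same for $\sigma^\pm_{a,b}$. So for $a,b\ge0$ none of these polynomials is zero.

\begin{lemma}\label{lem:hankel}
For the maximizing pattern, there is $\phi$ such that $\sigma_{a,b}>0$ for $a,b\ge0$, $a+b\le n$, and $v_{a,b}=\sigma_{a+1,b}/\sigma_{a,b+1}$ for $a+b\le n-1$.
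\end{lemma}
\begin{proof}
We first show that, for $a,b\ge0$,
\begin{align}
\sigma_{a,b}^2-\sigma_{a+1,b-1}\sigma_{a-1,b+1}&=\sigma^+_{a,b}\sigma^-_{a,b},\label{eq:A}\\
\sigma_{a,b}\sigma_{a,b+1}-\sigma_{a+1,b}\sigma_{a-1,b+1}&=\sigma^+_{a,b}\sigma^-_{a,b+1},\label{eq:B}\\
\sigma_{a,b}\sigma_{a+1,b}-\sigma_{a,b+1}\sigma_{a+1,b-1}&=\sigma^+_{a,b}\sigma^-_{a+1,b}.\label{eq:C}
\end{align}
For $a=0$ the first two are trivial, and the third follows from $z^b-z^{b-1}(z-1)=z^{b-1}$. Let $a\ge1$, and let $(l,l')$ be one of $(1,z)$, $(1,z-1)$, $(z,z-1)$. In each degree $k$, the basis $(l^{k-j}l'^j)_{j\le k}$ differs from $(z^j)_{j\le k}$ by a matrix of determinant one. The Desnanot--Jacobi identity for the matrix $[\Res_{z=1}z^il^{a-j}l'^jg]_{i,j=0}^a$ therefore reads
\[
\mathsf D_a[gl']\,\mathsf D_a[gzl]-\mathsf D_a[gl]\,\mathsf D_a[gzl']=\mathsf D_{a+1}[g]\,\mathsf D_{a-1}[gzll'].
\]
The first pair with $g=\phi z^{b-1}(z-1)^{-a-b}$ gives \eqref{eq:A}. The second with $g=\phi z^b(z-1)^{-a-b-1}$ gives \eqref{eq:B}. The third with $g=\phi z^{b-1}(z-1)^{-a-b-1}$ gives
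\[
\sigma^-_{a,b}\sigma_{a,b+1}-\sigma^-_{a,b+1}\sigma_{a,b}=\sigma^-_{a+1,b}\sigma_{a-1,b+1}.
\]
Multiply this by $\sigma^+_{a,b}$, substitute \eqref{eq:A}--\eqref{eq:B}, and cancel $\sigma_{a-1,b+1}$. The result is \eqref{eq:C}.

Put $\tilde v_{a,b}:=\sigma_{a+1,b}/\sigma_{a,b+1}$. The three identities become
\[
1-\frac{\tilde v_{a,b-1}}{\tilde v_{a-1,b}}=\frac{\sigma^+_{a,b}\sigma^-_{a,b}}{\sigma_{a,b}^2},\quad
1-\frac{\tilde v_{a,b}}{\tilde v_{a-1,b}}=\frac{\sigma^+_{a,b}\sigma^-_{a,b+1}}{\sigma_{a,b}\sigma_{a,b+1}},\quad
1-\frac{\tilde v_{a,b-1}}{\tilde v_{a,b}}=\frac{\sigma^+_{a,b}\sigma^-_{a+1,b}}{\sigma_{a,b}\sigma_{a+1,b}}.
\]
Hence $\tilde v$ satisfies \eqref{eq:EL} as an identity of rational functions of the $\phi_r$. Indeed, both sides equal $\sigma^+_{a,b}\sigma^-_{a+1,b+1}/(\sigma_{a,b}\sigma_{a+1,b+1})$.

We now choose the $\phi_r$ inductively, starting from $\tilde v_{0,0}=v_{0,0}=1$. Suppose that $\tilde v=v$ on the rows up to $r\le n-2$, and that $\sigma_{a,b}>0$ for $a+b\le r+1$. The entry $\tilde v_{0,r+1}=\sigma_{1,r+1}$ equals $\phi_{r+1}$ plus a function of $\phi_1,\dots,\phi_r$. Choose $\phi_{r+1}$ so that it equals $v_{0,r+1}$.

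Next apply \eqref{eq:EL} at $(a,b)=(0,r),(1,r-1),\dots,(r,0)$ in turn. At each stage, all entries other than $\tilde v_{a+1,b}$ are known to agree with those of $v$, and $\sigma_{a+1,b+1}>0$. So no denominator vanishes, and the equation is affine in $\tilde v_{a+1,b}$ with nonzero slope. It forces $\tilde v_{a+1,b}=v_{a+1,b}$, and then $\sigma_{a+2,b}>0$.
\end{proof}

\subsection{An eigenfunction}

\begin{lemma}\label{lem:eigen}
Suppose that
\begin{equation}\label{eq:twist}
\sigma_{n-b,b}=\exp\Big(\sum_{k=1}^{n-1}\gamma_k\,(k\wedge b)\big(n-(k\vee b)\big)\Big),\qquad0\le b\le n .
\end{equation}
Then $\phi'(1)$ is an eigenvalue of the tilted generator of the ring.
\end{lemma}
\begin{proof}
\textbf{Step 1, operators.} Consider germs of analytic functions at $\one:=(1,\dots,1)\in\mathbb C^n$. For $1\le i<n$ let
\[
\pi_if:=\frac{z_if-z_{i+1}f|_{z_i\leftrightarrow z_{i+1}}}{z_i-z_{i+1}},
\qquad
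(\Omega f)(z):=\phi(z_1)f(z_2,\dots,z_n,z_1),
\qquad
\pi_0:=\Omega\pi_{n-1}\Omega^{-1}.
\]
We recall the standard properties of $\pi_1,\dots,\pi_{n-1}$ \cite{Mac}. They are idempotent, fix $1$, satisfy the braid relations, and commute with multiplication by symmetric functions. Their product along a reduced word of the longest permutation maps $f$ to $\sum_{w\in S_n}w\big(f\prod_{i<j}\frac{z_i}{z_i-z_j}\big)$.

The operator $\Omega$ also commutes with symmetric functions, and $\Omega^n$ is multiplication by $\prod_i\phi(z_i)$. Hence $\Omega\pi_i\Omega^{-1}=\pi_{i+1}$ for all $i\in\Z/n\Z$, and the braid relations extend to $\pi_0$. At the point $\one$,
\[
\pi_if-f=(\partial_i-\partial_{i+1})f\quad(1\le i<n),\qquad\pi_0f-f=(\partial_n-\partial_1)f+\phi'(1)f .
\]
Summing gives
\begin{equation}\label{eq:telescope}
\sum_{i\in\Z/n\Z}(\pi_if-f)(\one)=\phi'(1)f(\one).
\end{equation}

\textbf{Step 2, configurations.} Let $\mathbb X$ be the set of integer vectors $X_1<\dots<X_n$ with distinct residues modulo $n$, and let $X^0:=(1,\dots,n)$. We regard $X_j$ as the lifted position of the label $j$. Let $j,j'$ be the labels at the sites $i,i+1$ of the ring, and write $X_j=i+n\alpha$, $X_{j'}=i+1+n\alpha'$. If $j>j'$, let $X^{(i)}\in\mathbb X$ be obtained by increasing $X_j$ and decreasing $X_{j'}$ by one. Otherwise let $X^{(i)}:=X$. These moves lift the dynamics of the ring.

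Associate to $X$ the bijection $w$ of $\Z$ with $w(k)=X_k$ for $1\le k\le n$ and $w(k+n)=w(k)+n$. Write $w$ as a reduced word in the affine transpositions $s_i$, times a power of the shift $k\mapsto k+1$. Let $\pi_w$ be the corresponding product of the $\pi_i$ and $\Omega$. By the braid relations it depends only on $w$. Put $F_X:=\pi_w1$. We claim that
\begin{equation}\label{eq:action}
\pi_iF_X=F_{X^{(i)}},\qquad\Omega F_X=F_{X+\one}.
\end{equation}
The second identity is clear. For the first, recall that $s_iw$ is longer than $w$ exactly when $w^{-1}(i)<w^{-1}(i+1)$ \cite[Section~8.3]{BB}, that is, when $j-n\alpha<j'-n\alpha'$. There are three cases.
\begin{itemize}
\item If $j>j'$, then $\alpha>\alpha'$. So $s_iw$ is longer, and $\pi_iF_X=\pi_{s_iw}1=F_{X^{(i)}}$.
\item If $j<j'$ and $\alpha<\alpha'$, then $s_iw$ is shorter, and $\pi_i\pi_w=\pi_w$.
\item If $j<j'$ and $\alpha=\alpha'$, then $j'=j+1$ and $s_iw=ws_j$ is longer. So $\pi_iF_X=\pi_w\pi_j1=F_X$.
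\end{itemize}
Unless $X$ is a shift of $X^0$, the second case occurs for some $i$. Then $X$ results from the move $i$ applied to an element of $\mathbb X$ of smaller length. So every $X$ is reached from $X^0$ by shifts and moves.

\textbf{Step 3, factorization.} Let $a+b=n$, and let $E_a\in\Z^n$ have $b$ zeros followed by $a$ entries equal to $n$. We have $F_{X^0+a\one}=\phi(z_1)\cdots\phi(z_a)$. Sorting the sites $1,\dots,n$ completely turns $X^0+a\one$ into $X^0+E_a$. By \eqref{eq:action} and the symmetrization formula,
\[
F_{X^0+E_a}=\sum_{|S|=a}\ \prod_{i\in S}\Big(\phi(z_i)\prod_{j\notin S}\frac{z_i}{z_i-z_j}\Big)
=(-1)^{a(a-1)/2}\det\bigg[\sum_{k=1}^n\frac{z_k^{i+j+b}\phi(z_k)}{\prod_{k'\ne k}(z_k-z_{k'})}\bigg]_{i,j=0}^{a-1}.
\]
The second equality is the Cauchy--Binet formula. Each entry is the sum of the residues of $z^{i+j+b}\phi(z)/\prod_k(z-z_k)$. So $F_{X^0+E_a}$ is a symmetric function with value $\sigma_{a,b}$ at $\one$. Shifts and moves commute with adding $E_a$, and the operators commute with symmetric functions. Hence
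\begin{equation}\label{eq:factor}
F_{X+E_a}(\one)=\sigma_{a,b}F_X(\one),\qquad X\in\mathbb X .
\end{equation}

Let $Y_k(X):=\frac kn\sum_{j\le n}(X_j-j)-\sum_{j\le k}(X_j-j)$. It increases by one at each jump of the TASEP of labels $\le k$, and is unchanged by other moves. Adding $E_a$ increases it by $(k\wedge b)(n-(k\vee b))$. By \eqref{eq:twist} and \eqref{eq:factor}, the function
\[
\Psi(X):=F_X(\one)\exp\Big(-\sum_k\gamma_kY_k(X)\Big)
\]
is invariant under adding any $E_a$. Since $E_1,\dots,E_n$ generate $n\Z^n$, it depends only on the configuration on the ring. By \eqref{eq:telescope} and \eqref{eq:action},
\[
\sum_i\Big(e^{\sum_k\gamma_k(Y_k(X^{(i)})-Y_k(X))}\Psi(X^{(i)})-\Psi(X)\Big)=\phi'(1)\Psi(X).
\]
This is the eigenvalue equation, and $\Psi(X^0)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}(a)]
Take $\phi$ from Lemma~\ref{lem:hankel}. The logarithms of both sides of \eqref{eq:twist} vanish at $b=0,n$ and have second difference $-n\gamma_b$. So \eqref{eq:twist} holds, and
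\[
\lambda(\gamma):=e^{y_{0,0}}-1=v_{0,1}-1=\sigma_{1,1}-1=\phi'(1)
\]
is an eigenvalue. It is continuous in $\gamma$. It tends to $0$ as $\gamma\to0$, since $0\le y_{0,0}\le n\sum_k\gamma_k$.

For every real $\gamma$ the Perron--Frobenius eigenvalue $\Lambda_n(\gamma)$ is algebraically simple. It is therefore continuous, and locally uniformly separated from the rest of the spectrum. So the set $\{\lambda=\Lambda_n\}$ is open and closed in $(0,\infty)^{n-1}$. It contains all small $\gamma$, because $\Lambda_n(0)=0$. By connectedness it is the whole orthant.
\end{proof}

\section{Thermodynamic Limit: Proof of Theorem~\ref{thm:ring}(b)}\label{sect:limit}

\subsection{A conservation law and an entropy inequality}
For the maximizing pattern and $a+b\le n-2$, let $Z_{a,b}$ be the common value of the two sides of \eqref{eq:EL}. Put $U_{a,b}:=Z_{a,b}/(1-Z_{a,b})$. Theorem~\ref{thm:ring}(a) states that $U_{0,0}=\Lambda_n$. On each side of \eqref{eq:EL}, the denominator dominates one factor of the numerator. This gives
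\begin{equation}\label{eq:Ubound}
0<U_{a,b}\le e^{x_{a,b}\wedge y_{a,b}}-1 .
\end{equation}

\begin{lemma}\label{lem:entropy}
For $0\le r\le n-2$ we have $\sum_{a+b=r}U_{a,b}=\Lambda_n$. Moreover,
\[
r\longmapsto\sum_{a+b=r}U_{a,b}\log\big((r+1)U_{a,b}\big)\quad\text{is nondecreasing.}
\]
\end{lemma}
\begin{proof}
\textbf{Step 1, a random walk.} For $a,b\ge1$ with $a+b\le n-1$, write
\[
(v_1,v_2,v_3,v_4):=(v_{a-1,b},v_{a,b},v_{a-1,b-1},v_{a,b-1}),\qquad
\mathsf K:=v_1v_2+v_1v_3-v_2v_3-v_1v_4 .
\]
Both $v_2$ and $v_3$ lie strictly between $v_4$ and $v_1$. Define $\mathsf p=\mathsf p_{a,b}$ and $\mathsf q=\mathsf q_{a,b}$ in $(0,1)$ by
\[
\mathsf p=\frac{v_3(v_1-v_2)}{\mathsf K},\quad1-\mathsf p=\frac{v_1(v_2-v_4)}{\mathsf K},\quad
\mathsf q=\frac{v_1(v_3-v_4)}{\mathsf K},\quad1-\mathsf q=\frac{v_2(v_1-v_3)}{\mathsf K}.
\]
The left side of \eqref{eq:EL} at $(a-1,b)$ and the right side at $(a,b-1)$ give
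\begin{equation}\label{eq:Uloc}
\begin{aligned}
U_{a-1,b}&=\frac{(v_1-v_2)(v_1-v_3)}{\mathsf K}=\mathsf p\Big(\frac{v_1}{v_3}-1\Big)=(1-\mathsf q)\Big(\frac{v_1}{v_2}-1\Big),\\
U_{a,b-1}&=\frac{v_1(v_2-v_4)(v_3-v_4)}{v_4\mathsf K}=(1-\mathsf p)\Big(\frac{v_3}{v_4}-1\Big)=\mathsf q\Big(\frac{v_2}{v_4}-1\Big).
\end{aligned}
\end{equation}
Set $\mathsf q_{a,0}:=0$ and $\mathsf q_{0,b}:=1$ for $a,b\ge1$. Then the last expression for $U_{a-1,b}$ remains valid at $b=0$, and the last expression for $U_{a,b-1}$ at $a=0$. Now compare two expressions that contain the same ratio of $v$'s. For $a+b\le n-2$ this gives
\[
\mathsf p_{a+1,b}U_{a,b-1}=\mathsf q_{a,b}U_{a,b}\quad(b\ge1),\qquad
(1-\mathsf p_{a,b+1})U_{a-1,b}=(1-\mathsf q_{a,b})U_{a,b}\quad(a\ge1).
\]
Consider the walk from $(0,0)$ that steps from $(a,b)$ to $(a,b+1)$ with probability $\mathsf p_{a+1,b+1}$, and to $(a+1,b)$ otherwise. By the last display and induction, it visits $(a,b)$ with probability $U_{a,b}/\Lambda_n$. This proves the first assertion. It also shows that, given a visit to $(a,b)$, the walk came from $(a,b-1)$ with probability $\mathsf q_{a,b}$.

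\textbf{Step 2, a local inequality.} We claim that
\begin{equation}\label{eq:key}
\big(\mathsf qU_{a-1,b}+(1-\mathsf q)U_{a,b-1}\big)\Big(\frac{\mathsf p}{U_{a-1,b}}+\frac{1-\mathsf p}{U_{a,b-1}}\Big)\ge1 .
\end{equation}
Let $d_i:=v_i-v_4$. By \eqref{eq:Uloc}, the two factors are
\[
\frac{v_1(v_1-v_3)d_3}{v_4\mathsf K^2}(d_2^2+v_4d_1)\qquad\text{and}\qquad\frac{d_3^2+v_4d_1}{(v_1-v_3)d_3}.
\]
Also $\mathsf K=(v_4d_1-d_2d_3)+d_1(d_2+d_3)$. The Cauchy--Schwarz inequality gives
\[
\mathsf K^2\le\Big(1+\frac{d_1}{v_4}\Big)\big((v_4d_1-d_2d_3)^2+v_4d_1(d_2+d_3)^2\big)=\frac{v_1}{v_4}(d_2^2+v_4d_1)(d_3^2+v_4d_1),
\]
which is \eqref{eq:key}.

\textbf{Step 3, summation.} Let $W_r$ be the value of $U$ at the position of the walk in row $r$, and let $e_r:=\Ex[W_r/W_{r+1}]$. Then $e_0=2$. For $1\le r\le n-3$, with both sums taken over $a,b\ge1$ such that $a+b=r+1$,
\begin{align*}
\Lambda_n(2-e_r)&=\sum\big(\mathsf q_{a,b}U_{a-1,b}+(1-\mathsf q_{a,b})U_{a,b-1}\big),\\
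\Lambda_ne_{r-1}&=\sum U_{a-1,b-1}^2\Big(\frac{\mathsf p_{a,b}}{U_{a-1,b}}+\frac{1-\mathsf p_{a,b}}{U_{a,b-1}}\Big).
\end{align*}
For the first identity, condition on the position in row $r+1$, and use that each site of row $r$ has two neighbors in row $r+1$. For the second, condition on the position in row $r-1$. By \eqref{eq:key} and Cauchy--Schwarz, the product of the right sides is at least $(\sum U_{a-1,b-1})^2=\Lambda_n^2$. Thus $e_r\le2-1/e_{r-1}$, and by induction $e_r\le\frac{r+2}{r+1}$. Jensen's inequality now gives $\Ex\log((r+1)W_r)\le\Ex\log((r+2)W_{r+1})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ring}(b)}
Let $\gamma$ be as in \eqref{eq:gamma} and put $\delta:=1/(n-1)$. We regard an array indexed by $(a,b)$ as a step function on $\triangle$, constant on each cell $\delta(a,b)+[0,\delta)^2$. Let $u^n$, $w^n=(x^n,y^n)$ and $U^n$ denote the maximizing pattern, its gaps, and the array $(U_{a,b})$.

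\textbf{Step 1, uniform integrability.} In row $n-2$ we have $x_{a,b}+y_{a,b}=n\gamma_{b+1}$. By \eqref{eq:Ubound}, $U_{a,b}\le e^{\|m\|_\infty+1/n}-1$ in that row. Lemma~\ref{lem:entropy} then gives
\begin{equation}\label{eq:bulk}
\frac{\Lambda_n}n\le e^{\|m\|_\infty+1/n}-1,\qquad\frac{\Lambda_n}n=\int_\triangle U^n+O(1/n).
\end{equation}
It also gives $\sum_{a+b=r}U_{a,b}\log U_{a,b}\le Cn\log\frac{Cn}{r+1}$. Summing over $r$ shows that $\int_\triangle U^n\log U^n$ is bounded. Hence $(U^n)$ is uniformly integrable.

\textbf{Step 2, convergence of the maxima.} Let $B_*$ be the supremum of $\int_\triangle B(\nabla'u)$ over $\mathscr U(m)$. For $u\in\mathscr U(m)$, the array $\delta^{-1}u(\delta a,\delta b)+b/n$ is a pattern for $\gamma$. Its gaps converge to $\nabla'u$ wherever $u$ is differentiable. Since $B$ is bounded and continuous,
\begin{equation}\label{eq:liminf}
\liminf_n\int_\triangle B(w^n)\ge B_* .
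\end{equation}

The functions $\delta u^n$ are uniformly bounded and coordinatewise monotone. So every subsequence has a further subsequence along which they converge in $L^1$. Because $u_{n-1-b,b}\le u_{a,b}\le u_{a,n-1-a}$, the limit has a version $u\in\mathscr U(m)$. The gaps $w^n$ are nonnegative and, by telescoping, bounded in $L^1$. In the interior of $\triangle$ they converge to the distributional derivatives $(-\partial_au,\partial_bu)$. These are nonnegative measures whose absolutely continuous parts have density $\nabla'u$.

Pass to a further subsequence along which $w^n$ generates a Young measure. That is, there are probability measures $(\nu_q)_{q\in\triangle}$ on $[0,\infty)^2$ such that $F(w^n)\to\int Fd\nu_q$ weakly-$*$ in $L^\infty(\triangle)$, for every bounded continuous $F$. By truncation, the barycenter $\bar\nu_q$ satisfies $\bar\nu_q\le\nabla'u(q)$ coordinatewise, for a.e.\ $q$. Concavity and monotonicity of $B$ give
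\[
\lim_n\int_\triangle B(w^n)=\int_\triangle\Big(\int Bd\nu_q\Big)dq\le\int_\triangle B(\bar\nu_q)dq\le\int_\triangle B(\nabla'u)\le B_* .
\]
By \eqref{eq:liminf}, equality holds throughout. In particular $u$ is a maximizer.

\textbf{Step 3, convergence of $U^n$.} Let $\triangle_+:=\{B(\nabla'u)>0\}$. For a.e.\ $q\in\triangle_+$, equality in Step~2 places $\bar\nu_q$ in the open quadrant. Strict monotonicity then gives $\bar\nu_q=\nabla'u(q)$, and strict concavity shows that $\nu_q$ is a point mass. So $w^n\to\nabla'u$ in measure on $\triangle_+$. The same holds after shifting $w^n$ by one cell. For $b\ge1$,
\[
Z_{a,b}=\frac{(1-e^{-x_{a,b}})(1-e^{-y_{a,b-1}})}{1-e^{-x_{a,b-1}-y_{a,b-1}}}.
\]
If $Z=(1-e^{-x})(1-e^{-y})/(1-e^{-x-y})$, then $Z/(1-Z)=U(x,y)$. Hence $U^n\to U(\nabla'u)$ in measure on $\triangle_+$.

For a.e.\ $q\notin\triangle_+$, the measure $\nu_q$ is carried by $\{xy=0\}$. So $x^n\wedge y^n\to0$ in measure off $\triangle_+$. By \eqref{eq:Ubound}, $U^n\to0=U(\nabla'u)$ in measure there. Step~1 now shows that $\Lambda_n/n\to\int_\triangle U(\nabla'u)$ along the subsequence.

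\textbf{Step 4, independence of the maximizer.} Let $u'$ be another maximizer. Since $\frac12(u+u')\in\mathscr U(m)$, the function $B$ is affine on the segment between $\nabla'u(q)$ and $\nabla'u'(q)$, for a.e.\ $q$. These two points therefore either coincide or both lie in $\{xy=0\}$. In both cases $U$ takes the same value at them. Thus $\Lambda(m)$ is well defined, and the whole sequence $\Lambda_n/n$ converges to it. The bound on $\Lambda(m)$ follows from \eqref{eq:bulk}.\qed

\begin{thebibliography}{99}\small
\bibitem{AKSS} C. Arita, A. Kuniba, K. Sakai, T. Sawabe. Spectrum of a multi-species asymmetric simple exclusion process on a ring. \emph{J. Phys. A} 42 (2009).
\bibitem{BGS} R. Basu, S. Ganguly, A. Sly. Upper tail large deviations in first passage percolation. \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{BB} A. Bj\"orner, F. Brenti. \emph{Combinatorics of Coxeter Groups}. Springer, 2005.
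\bibitem{BCF} A. Borodin, I. Corwin, P. L. Ferrari. Anisotropic $(2+1)$d growth and Gaussian limits of $q$-Whittaker processes. \emph{Probab. Theory Related Fields} 172 (2018).
\bibitem{Can} L. Cantini. Algebraic Bethe ansatz for the two species ASEP with different hopping rates. \emph{J. Phys. A} 41 (2008).
\bibitem{CC} Y. Chabrillac, J.-P. Crouzeix. Continuity and differentiability properties of monotone real functions of several real variables. \emph{Math. Programming Stud.} 30 (1987).
\bibitem{CZ} Y. Chow, Y. Zhang. Large deviations in first-passage percolation. \emph{Ann. Appl. Probab.} 13 (2003).
\bibitem{DDV} S. Das, D. Dauvergne, B. Vir\'ag. Upper tail large deviations of the directed landscape. arXiv:2405.14924.
\bibitem{dGKW} J. de Gier, R. Kenyon, S. S. Watson. Limit shapes for the asymmetric five vertex model. \emph{Comm. Math. Phys.} 385 (2021).
\bibitem{DZ} A. Dembo, O. Zeitouni. \emph{Large Deviations Techniques and Applications}, 2nd ed. Springer, 1998.
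\bibitem{DE} B. Derrida, M. R. Evans. Bethe ansatz solution for a defect particle in the asymmetric exclusion process. \emph{J. Phys. A} 32 (1999).
\bibitem{DL} B. Derrida, J. L. Lebowitz. Exact large deviation function in the asymmetric exclusion process. \emph{Phys. Rev. Lett.} 80 (1998).
\bibitem{FM} P. A. Ferrari, J. B. Martin. Stationary distributions of multi-type totally asymmetric exclusion processes. \emph{Ann. Probab.} 35 (2007).
\bibitem{Giv} A. Givental. Stationary phase integrals, quantum Toda lattices, flag manifolds and the mirror conjecture. In \emph{Topics in Singularity Theory}, AMS, 1997.
\bibitem{IIM} T. Ikeda, S. Iwao, T. Maeno. Peterson isomorphism in $K$-theory and relativistic Toda lattice. \emph{Int. Math. Res. Not.} (2020).
\bibitem{Jen} L. Jensen. \emph{Large deviations of the asymmetric simple exclusion process in one dimension}. Ph.D. thesis, New York University, 2000.
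\bibitem{Lam} T. Lam. The shape of a random affine Weyl group element and random core partitions. \emph{Ann. Probab.} 43 (2015).
\bibitem{LSS} T. Lam, A. Schilling, M. Shimozono. $K$-theory Schubert calculus of the affine Grassmannian. \emph{Compos. Math.} 146 (2010).
\bibitem{LP} G. Last, M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.
\bibitem{LT} C. Lecouvey, P. Tarrago. Alcove random walks, $k$-Schur functions and the minimal boundary of the $k$-bounded partition poset. arXiv:1801.08313.
\bibitem{Leo} C. L\'eonard. Large deviations for Poisson random measures and processes with independent increments. \emph{Stochastic Process. Appl.} 85 (2000).
\bibitem{Mac} I. G. Macdonald. \emph{Notes on Schubert Polynomials}. LaCIM, Montr\'eal, 1991.
\bibitem{OT} S. Olla, L.-C. Tsai. Exceedingly large deviations of the totally asymmetric exclusion process. \emph{Electron. J. Probab.} 24 (2019). arXiv:1708.07052.
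\bibitem{QT} J. Quastel, L.-C. Tsai. Hydrodynamic large deviations of TASEP. \emph{Comm. Pure Appl. Math.} 78 (2025).
\bibitem{Rie} K. Rietsch. A mirror construction for the totally nonnegative part of the Peterson variety. \emph{Nagoya Math. J.} 183 (2006).
\bibitem{Rost} H. Rost. Non-equilibrium behaviour of a many particle process: density profile and local equilibria. \emph{Z. Wahrsch. Verw. Gebiete} 58 (1981).
\bibitem{Sep} T. Sepp\"al\"ainen. Coupling the totally asymmetric simple exclusion process with a moving interface. \emph{Markov Process. Related Fields} 4 (1998).
\bibitem{Tak} M. Takigiku. A Pieri-type formula and a factorization formula for sums of $K$-$k$-Schur functions. arXiv:1802.06335.
\bibitem{Var} S. R. S. Varadhan. Large deviations for the asymmetric simple exclusion process. \emph{Adv. Stud. Pure Math.} 39 (2004).
\bibitem{Ver} J. Verges. Large deviation principle at speed $n^d$ for the random metric in first-passage percolation. arXiv:2404.09589.
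\end{thebibliography}
\end{document}
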